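\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bL}{\pmb L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}
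\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trop}{trop}

\title{Chern--Weil theory and proportionality\\ on mixed Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Mumford's theorem on invariant metrics to automorphic vector bundles of any rank on mixed Shimura varieties of any type. Twists by Jacobi line bundles and by toric metrics are allowed. All polynomials in the Chern forms are integrable on every subvariety and define closed currents. Their classes are products of Chern classes of canonical extensions with $b$-divisors. We deduce a proportionality theorem which expresses the resulting Chern numbers through the compact dual and an integral over a convex body, and a Hilbert--Samuel formula for automorphic forms. Finally, we prove a Chern--Weil theorem for variations of mixed Hodge structure with two adjacent weights or of biextension type. We show that the Chern forms of a general admissible variation need not be locally integrable.
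\end{abstract}

\section{Introduction}

Automorphic vector bundles carry natural hermitian metrics, and these become singular at the boundary of a compactification. Before such metrics can be used in intersection theory, one has to know that their Chern forms can be integrated and what the integrals compute. For pure Shimura varieties this was settled by D.~Mumford in \cite{Mum}.

\begin{theorem}[Mumford]
A fully decomposed automorphic vector bundle on a pure Shimura variety of neat level has a unique extension to a smooth toroidal compactification on which the invariant metric is good. The Chern forms represent the Chern classes of this extension, and the Chern numbers are proportional to those of the corresponding bundle on the compact dual.
\end{theorem}

J.~I.~Burgos Gil, J.~Kramer and U.~K\"uhn found in \cite{BKK} that this fails for Jacobi forms on the universal elliptic curve, and that in this example a $b$-divisor restores the Chern--Weil formula. The problem of doing the same on mixed Shimura varieties in general motivated A.~M.~Botero's intersection theory of toric $b$-divisors \cite{Bot}.

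The line bundles of Siegel--Jacobi forms were then treated by Botero, Burgos Gil, D.~Holmes and R.~de Jong in \cite{BBHJ}. Integration formulae for line bundles in the setting of X.~Yuan and S.-W.~Zhang \cite{YZ} are due to T.~Gauthier and G.~Vigny \cite{GV} and to R.~Guo \cite{Guo}. In higher rank, M.~Xia \cite{Xia} proved a Chern--Weil formula in top degree for the metrics that he calls $\mathcal I$-good. He expressed the expectation that these are the singularities occurring on mixed Shimura varieties. An algebraic theory of automorphic sheaves on toroidal compactifications was given by F.~H\"ormann \cite{Hor}.

In this article we prove the extension theorem, the Chern--Weil theorem and the proportionality theorem for mixed Shimura varieties of arbitrary type and bundles of arbitrary rank. Mumford bounds curvature by a metric of Poincar\'e growth. We bound it instead by an arbitrary K\"ahler form of finite mass. Homogeneity provides such a bound in the mixed case, and the bound is still strong enough for Stokes' theorem. Our results concern complex geometry, and we do not construct an arithmetic Chow ring.

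The article is organized as follows. Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:tempered} we study forms bounded by a K\"ahler form of finite mass, and in Section~\ref{sec:cw} we derive a general Chern--Weil criterion from them.

In Section~\ref{sec:shimura} we consider a connected mixed Shimura variety $\cM$ of neat split level. Such levels are cofinal. There are fibrations
\[
\cM\longrightarrow\cA\longrightarrow S,
\]
where $S$ is pure, $\cA$ is an abelian scheme over $S$, and $\cM$ is a torsor over $\cA$ under a torus. Let $M$ and $N$ be the character and cocharacter lattices of this torus. A line bundle $L$ of Jacobi type on $\cA$ and a smooth concave Lipschitz function $\phi$ on $N_\R$ determine a hermitian line bundle $L_\phi$ on $\cM$ (Definition~\ref{def:twist}). Our first result is the following.

\begin{theorem}\label{thm:A}
Let $f\colon B\to\cM$ be a morphism from a smooth quasi-projective variety, and let $X$ be any smooth projective compactification of $B$ with simple normal crossing boundary.
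\begin{enumerate}
\item Let $E$ be an automorphic vector bundle on $\cM$. Then $f^*E$ has a unique extension $\overline E$ to $X$ on which the invariant metrics have logarithmic growth. The functor $E\mapsto\overline E$ is exact.
\item The metric of $f^*L_\phi$ is integrable, and so determines a $b$-divisor $\bL_\phi$.
\item Consider any polynomial in the Chern forms of finitely many bundles $f^*E$, with arbitrary invariant metrics, and of finitely many bundles $f^*L_\phi$. It is integrable and defines a closed current on $X$. The class of this current is the incarnation on $X$ of the same polynomial in the classes $c_i(\overline E)$ and $\bL_\phi$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:prop} we compute the Chern numbers. Let $d=\dim S$, let $A$ be a fibre of $\cA\to S$, and put $a=\dim A$, $r=\rk N$ and $n=d+a+r$. Each $\chi\in M$ gives a line bundle $L_\chi$ on $\cA$. Hence we obtain a polynomial on $M_\R$,
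\[
p_L(\chi)=\int_A\bigl(c_1(L)+c_1(L_\chi)\bigr)^a .
\]
Let $\Delta_\phi\subseteq M_\R$ be the closure of the stability set of $\phi$. Let $\check\cD$ be the compact dual of $S$, and let $v(S)=\int_Sc_1(K_S)^d/\int_{\check\cD}c_1(K_{\check\cD})^d$ be Hirzebruch's constant.

\begin{theorem}\label{thm:B}
Let $\Phi$ be a homogeneous polynomial of degree $q\le n$ in the Chern classes of automorphic vector bundles on $\cM$. For any choice of invariant metrics,
\[
\int_\cM\Phi(E,h)\wedge c_1(L_\phi)^{n-q}=\Phi(\overline E)\cdot\bL_\phi^{\,n-q}.
\]
This number is zero if $q\ne d$. If $q=d$, it equals
\[
v(S)\cdot\int_{\check\cD}\Phi(\check E)\cdot\frac{(a+r)!}{a!}\int_{\Delta_\phi}p_L(\chi)\,d\chi .
\]
\end{theorem}

For $a=r=0$ this is Hirzebruch--Mumford proportionality. For $d=a=0$ it is the formula $n!\vol(\Delta_\phi)$ of \cite{Bot} for the degree of a nef toric $b$-divisor. For line bundles on the universal abelian variety it gives the degrees found in \cite{BKK,BBHJ}. The last factor has the shape of the formula of J.~Hofscheier, A.~Khovanskii and L.~Monin for toric bundles over a compact base \cite{HKM}. We also obtain the asymptotic dimension of spaces of vector valued automorphic forms on $\cM$ (Corollary~\ref{cor:hs}).

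In the pure case, E.~Cattani, A.~Kaplan and W.~Schmid \cite{CKS} and J.~Koll\'ar \cite{Kol} extended the Chern--Weil theorem from Shimura varieties to all polarized variations of Hodge structure. In Section~\ref{sec:vmhs} we ask for the mixed analogue.

\begin{theorem}\label{thm:C}
\begin{enumerate}
\item Let $\VV$ be an admissible graded-polarized integral variation of mixed Hodge structure on $B$ with unipotent local monodromy. Assume that $W_{-2}\End(\VV)$ is zero or of type $(-1,-1)$. Give the Hodge bundles $F^p$ and $\Gr_F^p$ the mixed Hodge metric. Then every polynomial in their Chern forms is integrable and represents the corresponding class of the canonical extensions.
\item For every $k\ge3$ there is an admissible variation on a product of two punctured discs, with weights $0$ and $-k$, for which the form $c_2(F^0)$ is not integrable near the origin.
\end{enumerate}
\end{theorem}

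\section{Notation and basic facts}\label{sec:notation}

All varieties are defined over $\C$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $du\wedge d^cu=\frac i{2\pi}\partial u\wedge\bar\partial u$. A metric is a smooth hermitian metric, viewed as a squared norm.

Let $B$ be a smooth connected quasi-projective variety of dimension $n$. A \emph{compactification} of $B$ is a smooth projective variety containing $B$ as the complement of a simple normal crossing divisor. The compactifications form a directed set. We fix one of them, $X$, with boundary $D$ and a K\"ahler form $\omega$. We use the same letters for the pull-backs of $D$ and $\omega$ to compactifications $Y$ dominating $X$. The \emph{degree} of a $(1,1)$-class $\alpha$ on $Y$ is $\alpha\cdot\omega^{n-1}$.

Let $g=-\log|s_D|^2$, where $s_D$ is the canonical section of $\cO(D)$ and the metric is chosen so that $g\ge1$. The form $dd^cg$ extends smoothly to $X$. Another choice of $X$ changes $g$ by a bounded factor. If $f\colon B'\to B$ is a morphism, then $g\circ f=O(g')$, where $g'$ is the analogous function on $B'$.

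The \emph{mass} of a smooth closed semipositive $(1,1)$-form $T$ on $B$ is $\|T\|=\int_BT\wedge\omega^{n-1}$. The following facts are standard.

\begin{lemma}\label{lem:mass}
\begin{enumerate}
\item The mass of $T$ is finite if and only if $T=\theta+dd^cu$, where $\theta$ is a smooth closed $(1,1)$-form on some compactification and $u\le Cg$. In particular, this property is independent of $X$ and stable under pull-back by morphisms.
\item There is a constant $C_X$ such that $\int_BT_1\wedge\dots\wedge T_n\le C_X\|T_1\|\cdots\|T_n\|$ for all $T_1,\dots,T_n$ of finite mass.
\end{enumerate}
\end{lemma}

\begin{proof}
If the mass is finite, the extension of $T$ by zero is a closed positive current on $X$, by the Skoda--El Mir theorem. It has a quasi-plurisubharmonic potential, which is bounded above. Conversely, $u-Cg$ is bounded above and its $dd^c$ is bounded below by a smooth form on a compactification. Hence it extends as a quasi-plurisubharmonic function, and $T$ has finite mass.

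For the second part, the class of the extension of $T_i$ has norm $O(\|T_i\|)$. After adding a K\"ahler form on $X$, we may therefore suppose that this class is $C\|T_i\|[\omega]$, with $C$ depending only on $(X,\omega)$. The non-pluripolar product of closed positive currents in K\"ahler classes has total mass at most the product of the classes \cite[Section~1]{BEGZ}. On $B$ it is the pointwise product.
\end{proof}

For two metrics on a vector bundle over $B$ we write $h\approx_\varepsilon h'$ if
\[
C^{-1}e^{-\varepsilon g}h\le h'\le Ce^{\varepsilon g}h
\]
for some constant $C$.

\begin{Def}
Let $\overline E$ be a vector bundle on $X$ with a metric $h_0$. A metric $h$ on $\overline E|_B$ has \emph{logarithmic growth} on $\overline E$ if $C^{-1}g^{-c}h_0\le h\le Cg^ch_0$ for some $C,c>0$.
\end{Def}

In this case $h\approx_\varepsilon h_0$ for every $\varepsilon>0$. The local sections of $\overline E$ are then exactly the holomorphic sections over $B$ whose norm is bounded by a power of $g$. So $h$ determines $\overline E$.

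We now recall the $b$-divisors that we use, following \cite{YZ}. A \emph{model} of a line bundle $L$ on $B$ is a $\Q$-line bundle $L_Y$ extending $L$ to a compactification $Y$ dominating $X$. A metric on $L_Y$ restricts to a \emph{model metric} on $L$. Two model metrics satisfy $h\approx_\varepsilon h'$ if and only if, on a common compactification, the models differ by a boundary divisor lying between $-\varepsilon D$ and $\varepsilon D$.

\begin{Def}\label{def:adelic}
A metric $h$ on $L$ is \emph{adelic} if there are models $L_j$ whose model metrics satisfy $h_j\approx_{\varepsilon_j}h$ with $\varepsilon_j\to0$. We call $(L_j)$ an \emph{approximating sequence}. It is \emph{bounded} if each $c_1(L_j)$ is a difference of two nef classes whose degrees are bounded independently of $j$. The metric is \emph{integrable} if $(L,h)$ is the quotient of two line bundles carrying adelic metrics of semipositive curvature.
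\end{Def}

Adelic and integrable metrics are stable under pull-back and tensor product. Given a rational section of $L$, its divisors on the models $L_j$ converge coefficientwise to a Weil $b$-divisor with real coefficients. We denote it, and its class, by $\bL$.

More generally, a \emph{$b$-class} is a family of classes in $H^*(Y,\R)$, indexed by the compactifications and compatible with push-forward. Its members are its \emph{incarnations}. By Poincar\'e duality, a $b$-class is determined by its products with the cohomology classes of all $Y$.

\section{Tempered forms}\label{sec:tempered}

In this section we introduce our substitute for forms of Poincar\'e growth and prove two versions of Stokes' theorem for it.

\begin{Def}
A smooth form on $B$ is \emph{tempered} if its pointwise norm is bounded with respect to some K\"ahler form on $B$ of finite mass. The same definition applies to forms with values in a hermitian vector bundle, and in particular to curvature tensors.
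\end{Def}

A sum of two K\"ahler forms of finite mass is another one, so the tempered forms form an algebra. It contains the smooth forms on all compactifications and the closed semipositive $(1,1)$-forms of finite mass. By Lemma~\ref{lem:mass}, it is stable under pull-back, and tempered forms of top degree are absolutely integrable. Thus a tempered form defines a current on every compactification.

\begin{lemma}\label{lem:stokes}
\begin{enumerate}
\item Let $\alpha$ be a form of degree $2n-1$ such that $\alpha$ and $d\alpha$ are tempered. Then $\int_Bd\alpha=0$. Consequently, a closed tempered form defines a closed current on every compactification.
\item Let $T$ be a K\"ahler form of finite mass and let $\gamma$ be a closed real $(n-1,n-1)$-form with $|\gamma|_T\le1$. Let $u$ be a smooth function such that $dd^cu$ is tempered and $|u|\le\varepsilon g+O(1)$. Then
\[
\Bigl|\int_Bdd^cu\wedge\gamma\Bigr|\le C\varepsilon\|T\|^{n-1},
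\]
where $C$ depends only on $X$, $\omega$ and $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use cut-off functions of the kind employed in \cite{GV}. Let $\rho\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\kappa$ be a smooth function which vanishes on $[3,\infty)$ and satisfies $\kappa''\ge|\rho''|+(\rho')^2$. For $R\ge1$ put $\rho_R=\rho(g/R)$ and
\begin{align*}
\omega_R&=c\,\omega+dd^c\bigl(R\kappa(g/R)\bigr)\\
&=c\,\omega+\kappa'(g/R)\,dd^cg+R^{-1}\kappa''(g/R)\,dg\wedge d^cg .
\end{align*}
Since $dd^cg$ is smooth on $X$, we can choose $c$ independent of $R$ such that
\begin{equation}\label{eq:cutoff}
\pm R\,dd^c\rho_R\le\omega_R,\qquad R\,d\rho_R\wedge d^c\rho_R\le\omega_R .
\end{equation}
The function $\kappa(g/R)$ has compact support in $B$, so $\|\omega_R\|=c\|\omega\|$. Lemma~\ref{lem:mass} then gives, for every K\"ahler form $T$ of finite mass,
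\begin{equation}\label{eq:uniform}
\int_B\omega_R\wedge T^{n-1}\le C\|T\|^{n-1}.
\end{equation}

For the first part, choose $T$ such that $|\alpha|_T$ is bounded. By \eqref{eq:cutoff} and \eqref{eq:uniform}, we have $\int|d\rho_R|_T^2\,T^n=O(R^{-1})$. As $\int T^n$ is finite, the Cauchy--Schwarz inequality gives
\[
\int_B\rho_R\,d\alpha=-\int_Bd\rho_R\wedge\alpha=O(R^{-1/2}).
\]
The left hand side tends to $\int_Bd\alpha$ by dominated convergence. For the assertion on currents, apply this to the product of the closed form with a test form.

For the second part, \eqref{eq:cutoff} implies the pointwise bound
\[
|dd^c\rho_R\wedge\gamma|\le C_nR^{-1}\omega_R\wedge T^{n-1}.
\]
On the support of $\rho_R$ we have $|u|\le2\varepsilon R+O(1)$. Hence
\[
\Bigl|\int_B\rho_R\,dd^cu\wedge\gamma\Bigr|=\Bigl|\int_Bu\,dd^c\rho_R\wedge\gamma\Bigr|\le C\bigl(\varepsilon+O(R^{-1})\bigr)\|T\|^{n-1}.
\]
We conclude by letting $R\to\infty$.
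\end{proof}

\section{Chern--Weil theory for $b$-classes}\label{sec:cw}

In this section we show that a growth condition on the metric and a bound on the curvature suffice for Chern--Weil theory. No estimate for the connection is needed. In top degree the result is close to those of \cite{Guo,Xia}. We need it in all degrees, and the proof by Lemma~\ref{lem:stokes} is direct.

We start with an application of Demailly's approximation by multiplier ideals.

\begin{lemma}\label{lem:nef}
Let $h$ be an adelic metric on $L$ with semipositive curvature, and let $\varepsilon>0$. There is a model $L_Y$ whose model metrics satisfy $h_Y\approx_\varepsilon h$ and such that $c_1(L_Y)=\alpha-\alpha'$, with $\alpha$ and $\alpha'$ nef and $\deg\alpha'\le\varepsilon$.

Consequently, every integrable metric has tempered curvature and a bounded approximating sequence.
\end{lemma}

\begin{proof}
Fix a rational number $0<\delta\le\varepsilon/2$ and a model $L_0$ on $Y_0$ with model metric $h_0\approx_\delta h$. Then $h_1=h_0e^{-\delta g}$ is a model metric of $L_1=L_0+\delta D$, and $h=h_1e^{-\psi}$ with
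\[
-2\delta g-C\le\psi\le C.
\]
By the upper bound, $h$ extends to a singular metric on $L_1$ with positive curvature current. By the lower bound, the multiplier ideal $\mathcal J(k\psi)$ contains $\cO(-2k\delta D)$ for all sufficiently divisible $k$.

By Nadel vanishing and Castelnuovo--Mumford regularity, there is an ample divisor $H_0$ on $Y_0$, independent of $k$, such that $\cO(kL_1+H_0)\otimes\mathcal J(k\psi)$ is globally generated (see \cite{Dem}). Choose a compactification $Y$ dominating $Y_0$ on which $\mathcal J(k\psi)$ generates an invertible ideal $\cO(-Z)$. Then $0\le Z\le2k\delta D$. Put $L_Y=L_1-Z/k$. This model differs from $L_0$ by a divisor between $-\delta D$ and $\delta D$, so $h_Y\approx_{2\delta}h$. The classes $\alpha=L_Y+H_0/k$ and $\alpha'=H_0/k$ are nef, and $\deg\alpha'\le\varepsilon$ for large $k$.

For $\varepsilon\le1$, any two of the models so obtained differ by a divisor between $-2D$ and $2D$. Hence $\deg\alpha$ stays bounded as $\varepsilon\to0$. Finally, $c_1(L,h)$ has finite mass by Lemma~\ref{lem:mass}. The last assertion follows by taking quotients.
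\end{proof}

\begin{theorem}\label{thm:cw}
Consider finitely many vector bundles $\overline E_i$ on $X$, with metrics over $B$ of logarithmic growth and tempered curvature. Let $\Phi$ be a homogeneous polynomial in their Chern classes. Let $L_1,\dots,L_p$ be line bundles on $B$ with integrable metrics and bounded approximating sequences $(L_{k,j})_j$. Then
\[
\Omega=\Phi(E,h)\wedge c_1(L_1)\wedge\dots\wedge c_1(L_p)
\]
is tempered and defines a closed current on every compactification $Y$. For every smooth closed real form $\eta$ on $Y$ of complementary degree,
\begin{equation}\label{eq:cw}
\int_B\Omega\wedge\eta=\lim_{j\to\infty}\Phi(\overline E)\cdot L_{1,j}\cdots L_{p,j}\cdot[\eta].
\end{equation}
\end{theorem}

The products on the right are taken on common compactifications and do not involve the metrics. By \eqref{eq:cw}, their limits exist and do not depend on the sequences. They define a $b$-class, which we denote by $\Phi(\overline E)\cdot\bL_1\cdots\bL_p$.

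\begin{proof}
The first assertion follows from Lemmas~\ref{lem:nef} and~\ref{lem:stokes}. Both sides of \eqref{eq:cw} therefore depend only on $[\eta]$. By the Hodge decomposition we may assume that $\eta$ has the bidegree complementary to that of $\Omega$.

Suppose first that $\Phi=1$. In this step we use only that each $L_k$ has tempered curvature and a bounded approximating sequence. Add a small K\"ahler class to the two nef classes in Definition~\ref{def:adelic} and apply the $\partial\bar\partial$-lemma. This gives model metrics $h_{k,j}$ on $L_{k,j}$ with curvature
\[
\theta_{k,j}=T^+_{k,j}-T^-_{k,j},
\]
where the $T^\pm_{k,j}$ are K\"ahler forms whose masses are bounded independently of $j$. We have
\[
c_1(L_k)-\theta_{k,j}=dd^cu_{k,j},\qquad |u_{k,j}|\le\varepsilon_jg+O_j(1),\qquad\varepsilon_j\to0 .
\]
The difference between the left hand side of \eqref{eq:cw} and the $j$-th term on the right is $\sum_k\int_Bdd^cu_{k,j}\wedge\gamma_{k,j}$, where
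\[
\gamma_{k,j}=\eta\wedge\bigwedge_{l<k}\theta_{l,j}\wedge\bigwedge_{l>k}c_1(L_l).
\]
Let $T$ be a K\"ahler form of finite mass for which $\eta$ and the forms $c_1(L_k)$ are bounded. Put $T_j=T+\sum_k(T^+_{k,j}+T^-_{k,j})$. Then $\|T_j\|$ and $|\gamma_{k,j}|_{T_j}$ are bounded independently of $j$. By the second part of Lemma~\ref{lem:stokes}, the difference is $O(\varepsilon_j)$.

Now let $\Phi$ be arbitrary. For a hermitian bundle $E$, let $\pi\colon\mathbb P(E)\to B$ be the bundle of one-dimensional quotients, and let $\xi$ be the Chern form of the quotient metric on $\cO(1)$. The identity
\[
\sum_k\pi_*(\xi^k)=c(E^\vee,h^\vee)^{-1}
\]
holds for forms, and not only for classes \cite{Mou}. We may thus assume that $\Phi(E,h)$ is a product of forms $\pi_{i*}(\xi_i^{k_i})$, where the bundles $E_i$ may repeat.

Let $B'$ be the fibre product of the $\mathbb P(E_i)$ over $B$. The fibre product $X'$ of the $\mathbb P(\overline E_i)$ is a compactification of $B'$. The metric on $\cO_i(1)$ has logarithmic growth on $X'$, so it has a constant approximating sequence. Suppose that the curvature of $E_i$ is bounded with respect to a K\"ahler form $T$ of finite mass. The form $\xi_i$ is the sum of the fibrewise Fubini--Study form and a diagonal coefficient of this curvature. Hence $\xi_i+CT\ge0$ on $B'$ for some $C$. This form has finite mass by Lemma~\ref{lem:mass}, so $\xi_i$ is tempered. The first step now applies on $B'$ to the bundles $\cO_i(1)$ and $L_k$. Fubini's theorem and the projection formula give \eqref{eq:cw}.
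\end{proof}

\subsection*{Global sections}

For a hermitian algebraic vector bundle $F$ on $B$, let $H^0_{\mathrm{mod}}(B,F)$ be the space of algebraic sections $s$ with $|s|=O(e^{\varepsilon g})$ for every $\varepsilon>0$. For trivial $E$, the next result is a form of the Hilbert--Samuel theorem of \cite{YZ}.

\begin{prop}\label{prop:hs}
Let $E$ have a metric of logarithmic growth on an extension $\overline E$. Let $L$ have an adelic metric of semipositive curvature. Then
\[
\lim_{\ell\to\infty}\frac{\dim H^0_{\mathrm{mod}}(B,E\otimes L^\ell)}{\ell^n/n!}=\rk(E)\int_Bc_1(L)^n .
\]
\end{prop}

\begin{proof}
Take $L_Y$, $\alpha$ and $\alpha'$ as in Lemma~\ref{lem:nef}, with $\varepsilon$ rational. The space in question lies between the spaces of sections of $\overline E\otimes\cO(\lfloor\ell(L_Y\mp\varepsilon D)\rfloor)$. So the lower and upper limits lie between the numbers $\rk(E)\vol(L_Y\mp\varepsilon D)$.

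Let $H_0$ be an ample divisor on $X$ with $H_0-D$ effective. Monotonicity of the volume and Siu's inequality \cite[Theorem~2.2.15]{Laz} give
\[
\alpha^n-n\,\alpha^{n-1}\cdot(\alpha'+\varepsilon H_0)\le\vol(L_Y\mp\varepsilon D)\le(\alpha+\varepsilon H_0)^n .
\]
By Lemma~\ref{lem:mass}, a product of nef classes on $Y$ is at most $C_X$ times the product of their degrees. Hence both bounds equal $L_Y^n+O(\varepsilon)$. By Theorem~\ref{thm:cw}, $L_Y^n$ tends to $\int_Bc_1(L)^n$ as $\varepsilon\to0$.
\end{proof}

\section{Invariant metrics on mixed Shimura varieties}\label{sec:shimura}

In this section we verify the hypotheses of Theorem~\ref{thm:cw} on a mixed Shimura variety, and so prove Theorem~\ref{thm:A}.

\subsection*{Growth of the mixed Hodge metric}

A mixed Hodge structure has Deligne's bigrading
\begin{equation}\label{eq:deligne}
I^{p,q}=F^p\cap W_{p+q}\cap\Bigl(\overline{F^q}\cap W_{p+q}+\sum_{j\ge1}\overline{F^{q-j}}\cap W_{p+q-j-1}\Bigr).
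\end{equation}
It splits $F$ and $W$, and $\overline{I^{p,q}}\equiv I^{q,p}$ modulo $\bigoplus_{i<q,\,j<p}I^{i,j}$. It gives an isomorphism $\iota$ from $\Gr^W$ to the underlying complex vector space. If the graded pieces are polarized, the \emph{mixed Hodge metric} is the one for which $\iota$ is an isometry from the orthogonal sum of the Hodge metrics. If $\lambda$ is an endomorphism of type $(-1,-1)$, then $I^{p,q}(e^\lambda F)=e^\lambda I^{p,q}(F)$. So $e^\lambda$ is an isometry between the metrics attached to $F$ and to $e^\lambda F$. We refer to \cite{Pea} for these facts.

Let $\VV$ be an admissible graded-polarized variation on $B$ with unipotent local monodromy. Let $\cV$ be the associated flat bundle and $\overline\cV$ its canonical extension to $X$. We use two known results. First, $F$ extends to $\overline\cV$ in such a way that all $\Gr_F\Gr^W\overline\cV$ are locally free \cite{Kas}. Second, the Hodge metrics have logarithmic growth on $\Gr^W\overline\cV$ \cite{CKS}. Finer estimates of the following kind can be found in \cite{KNU}.

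\begin{lemma}\label{lem:growth}
The mixed Hodge metric has logarithmic growth on $\overline\cV$.
\end{lemma}

\begin{proof}
Work on a small polydisc in $X$. Choose a holomorphic isomorphism $e\colon\Gr^W\overline\cV\to\overline\cV$ which splits $W$ and identifies the filtrations $F$. Consider the unipotent automorphisms
\[
u=e^{-1}\iota,\qquad c=e^{-1}\bar e,\qquad\lambda=\iota^{-1}\bar\iota
\]
of $\Gr^W\cV$. They satisfy $c\bar u=u\lambda$.

In the standard frames of the canonical extensions, complex conjugation is given by matrices whose entries are polynomials in the logarithms of the absolute values of the boundary coordinates. By the estimate in the pure case, the Hodge norm of $c$ is therefore bounded by a power of $g$.

Denote by a subscript $k$ the component which lowers the weight by $k$. For $k\ge1$ we get
\[
u_k+\lambda_k-\bar u_k=c_k+\sum_{0<i<k}\bigl(c_i\bar u_{k-i}-u_i\lambda_{k-i}\bigr).
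\]
The Hodge components of the three terms on the left have types $(p,q)$ with $p+q=-k$. We have $p\ge0$ for $u_k$, because $u$ preserves $F$. Likewise $q\ge0$ for $\bar u_k$, while $p,q<0$ for $\lambda_k$. So the three terms are mutually orthogonal. By induction on $k$, the norms of $u_k$ and $\lambda_k$ are bounded by a power of $g$. The same then holds for $u$ and $u^{-1}$. The lemma follows, since the mixed Hodge norm of a vector $x$ is the Hodge norm of $u^{-1}e^{-1}x$.
\end{proof}

\subsection*{Mixed Shimura varieties}

Let $(P,\cX)$ be a connected component of a mixed Shimura datum in the sense of R.~Pink \cite{Pin}. As usual, we assume that $P$ has a faithful rational representation on which the points of $\cX$ induce a graded-polarizable variation of rational mixed Hodge structure, and we fix one.

Let $W$ be the unipotent radical of $P$, let $U\subseteq W$ be the part of weight $-2$, and put $V=W/U$. Fix a Levi decomposition $P=W\rtimes G$ and put $P^1=W\rtimes G^{\mathrm{der}}$. Let $\Gamma\subseteq P^1(\Q)\cap P^1(\R)^+$ be a neat arithmetic group which is \emph{split}, i.e.\ of the form $\Gamma_W\rtimes\Gamma_G$. Put $\cM=\Gamma\backslash\cX$. We use the following facts from \cite[Chapters~1--3 and~9]{Pin} and \cite[Part~II]{Wil}.

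\begin{enumerate}
\item The group $U$ is central in $P^1$, and $\Lie U$ has type $(-1,-1)$. The group $H=P^1(\R)^+U(\C)$ acts transitively on $\cX$ with compact stabilizers. The space $\cX$ is open in the $P^1(\C)$-orbit $\check\cX=P^1(\C)/Q$ of a Hodge filtration.
\item Let $\cD\subseteq\check\cD$ be the hermitian symmetric domain of $G$ and its compact dual. The Levi decomposition gives $\cD\subseteq\cX$, $\check\cD\subseteq\check\cX$ and a diffeomorphism $\cX\simeq\cD\times W(\R)\times iU(\R)$.
\item The quotient $\cM$ is a smooth quasi-projective variety. It is a torsor under the torus $\T=U(\C)/(\Gamma\cap U)$ over a projective abelian scheme $\cA$ over $S=\Gamma_G\backslash\cD$. The universal cover of $\cA$ is $\cX/U(\C)\simeq\cD\times V(\R)$, and the slices $\cD\times\{v\}$ are complex submanifolds. Morphisms of data induce algebraic morphisms.
\item The fixed representation and its tensor constructions give admissible variations on $\cM$. Their local monodromy is unipotent, because $\Gamma$ is neat.
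\end{enumerate}
By Borel's density theorem, tensors invariant under $\Gamma_G$ are invariant under $G^{\mathrm{der}}$. This applies in particular to polarizations.

Let $M$ and $N$ be the character and cocharacter lattices of $\T$. The projection to $iU(\R)$ is invariant under $P^1(\R)^+$. It gives a map $\trop\colon\cM\to N_\R$, which we normalize by
\[
\langle\chi,\trop(t\cdot x)\rangle=\langle\chi,\trop(x)\rangle-\log|\chi(t)|^2\qquad(\chi\in M,\ t\in\T).
\]

For an integer $m\ge2$, let $[m]$ be the automorphism of $P$ which is the identity on $G$ and multiplies the part of weight $-k$ of $\Lie W$ by $m^k$. If $m-1$ is sufficiently divisible, it maps a finite set of generators of $\Gamma_W$ into $\Gamma_W$. It then induces an endomorphism of $\cM$ lifting multiplication by $m$ on $\cA$. We have $[m](t\cdot x)=t^{m^2}\cdot[m]x$ and $\trop\circ[m]=m^2\trop$.

\subsection*{Line bundles of Jacobi type and toric twists}

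\begin{Def}
A hermitian line bundle $L$ on $\cA$ is \emph{of Jacobi type} if there is an algebraic isometry $[m]^*L\simeq L^{m^2}$ for some $m\ge2$. We denote its Chern form by $\beta_L$.
\end{Def}

A symmetric line bundle rigidified along the zero section is of Jacobi type for its canonical metric. On the universal abelian variety this covers the bundles of Siegel--Jacobi forms of weight zero. We fix a relatively ample bundle $L_0$ of this kind and write $\beta_0$ for its Chern form.

For $\chi\in M$, let $L_\chi$ be the line bundle on $\cA$ whose sections are the functions $s$ on $\cM$ with $s(t\cdot x)=\chi(t)s(x)$. Give it the metric $|s|^2e^{\langle\chi,\trop\rangle}$. The map $s\mapsto s\circ[m]$ shows that it is of Jacobi type. Its Chern form pulls back to
\[
\beta_\chi=-dd^c\langle\chi,\trop\rangle ,
\]
and we extend $\chi\mapsto\beta_\chi$ linearly to $M_\R$.

\begin{lemma}\label{lem:jacobi}
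Let $(L,h)$ be of Jacobi type. Then $h$ is adelic. On $\cD\times V(\R)$, the form $\beta_L$ is the pull-back of a constant $2$-form on $V(\R)$. It is invariant under $P^1(\R)^+$, and it is semipositive if $L$ is relatively ample.
\end{lemma}

\begin{proof}
The first assertion is Tate's limiting argument, as in \cite{YZ}. Let $h_0$ be a model metric and put $u=\log(h/h_0)$. Since $\cA\to S$ is proper, the function $g$ on $\cA$ is comparable to the pull-back of the function $g_S$ on $S$. The function $u-m^{-2}u\circ[m]$ compares the two model metrics $([m]^*h_0)^{1/m^2}$ and $h_0$, so it is $O(g_S)$. Taking the supremum over each compact fibre, we find that $u=O(g_S)$. The logarithm of the ratio of $h$ to the model metric $([m^j]^*h_0)^{1/m^{2j}}$ is $m^{-2j}u\circ[m^j]$. This is $O(m^{-2j}g_S)$, uniformly in $j$. Hence $h$ is adelic.

For the second assertion, expand $\beta_L$ in coordinates $(x,v)$ on $\cD\times V(\R)$. Let $b$ be the coefficient of a term containing $i$ differentials of $v$. The relation $[m]^*\beta_L=m^2\beta_L$ says that $b(x,mv)=m^{2-i}b(x,v)$. Since $b$ is periodic in $v$, it vanishes if $i<2$. If $i=2$, it is independent of $v$ by continuity at $0$. It is then independent of $x$, because $\beta_L$ is closed.

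This constant form is invariant under $\Gamma_G$, hence under $G^{\mathrm{der}}$. The complex submanifolds $\cD\times\{v\}$ are tangent to its kernel. On a fibre it is the translation invariant representative of $c_1(L)$, which is positive if $L$ is ample there. This proves the remaining assertions.
\end{proof}

\begin{Def}\label{def:twist}
Let $(L,h)$ be of Jacobi type, and let $\phi\colon N_\R\to\R$ be a smooth concave function with bounded gradient. We denote by $L_\phi$ the pull-back of $L$ to $\cM$ with the metric $h\,e^{\phi\circ\trop}$. We denote by $\Delta_\phi\subseteq M_\R$ the closure of the image of $\nabla\phi$. It is a compact convex set, equal to the closure of the stability set of $\phi$.
\end{Def}

When $\cM=\T$, these are the toric metrics whose singularities are described by nef toric $b$-divisors with real coefficients. In general, write $\trop=(u_1,\dots,u_r)$ in a basis of $N$. The chain rule gives
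\begin{equation}\label{eq:curv}
c_1(L_\phi)=\beta_L+\beta_{\nabla\phi(u)}+\sigma_\phi,\qquad
\sigma_\phi=-\frac i{2\pi}\sum_{k,l}\phi_{kl}(u)\,\partial u_k\wedge\bar\partial u_l\ge0 .
\end{equation}

\begin{prop}\label{prop:twist}
The metric of $L_\phi$ is adelic and integrable.
\end{prop}

\begin{proof}
The pull-back of $L_\chi$ to $\cM$ is the trivial bundle with the metric $e^{\langle\chi,\trop\rangle}$. By Lemma~\ref{lem:jacobi}, this metric is adelic for $\chi\in M$, and hence for $\chi\in M_\Q$. In particular $|\trop|=O(g)$.

We have $\phi(u)=\min_{\chi\in\Delta_\phi}\langle\chi,u\rangle+o(|u|)$ as $|u|\to\infty$. Approximating $\Delta_\phi$ by rational polytopes, we find for each $\varepsilon>0$ finitely many $\chi_i\in M_\Q$ with
\[
\bigl|\phi(u)-\min_i\langle\chi_i,u\rangle\bigr|\le\varepsilon|u|+O(1).
\]
The minimum of finitely many model metrics on the trivial bundle is a model metric up to a bounded factor. To see this, clear denominators and pass to a compactification on which the sum of the corresponding fractional ideals is invertible. It follows that $e^{\phi\circ\trop}$ is adelic, and so is the metric of $L_\phi$.

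Choose a lattice polytope containing $\Delta_\phi$. Choose $c\ge0$ such that $L\otimes L_\chi\otimes L_0^c$ is relatively ample for each of its vertices $\chi$. Then $\beta_L+\beta_\chi+c\beta_0\ge0$ for all $\chi\in\Delta_\phi$. By \eqref{eq:curv}, $L_\phi\otimes L_0^c$ has semipositive curvature, and so does $L_0^c$.
\end{proof}

\subsection*{Automorphic vector bundles}

\begin{Def}
An algebraic representation of $Q$ defines a homogeneous vector bundle $\check E$ on $\check\cX$. Its restriction to $\cX$ descends to an \emph{automorphic vector bundle} $E$ on $\cM$. An \emph{invariant metric} on $E$ is one induced by an $H$-invariant metric over $\cX$.
\end{Def}

The representation need not be semisimple, so $E$ need not come from $S$. The tangent bundle of $\cM$ is an example. Invariant metrics exist because the stabilizers are compact, and any two are mutually bounded by transitivity.

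\begin{prop}\label{prop:ext}
Let $f\colon B\to\cM$ be a morphism. Then $f^*E$ has a unique extension $\overline E$ to $X$ on which the invariant metrics have logarithmic growth, and $E\mapsto\overline E$ is exact.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the variety of filtrations of the fixed representation which induce filtrations of the given dimensions on the graded pieces for the weight. We first note that $\check\cX$ is closed in $\mathcal F$. Indeed, $\mathcal F$ maps to a product of flag varieties, and the fibres are affine spaces. The image of $\check\cX$ is the compact orbit $\check\cD$. Over a point of $\check\cD$, the set $\check\cX$ is an orbit of the unipotent group $W(\C)$, and such an orbit in an affine variety is closed. The claim follows by homogeneity over $\check\cD$.

Take a polydisc in $X$ with boundary coordinates $e^{2\pi iz_j}$. Let $\tilde f$ be a lift of $f$ to the universal cover of the complement of the boundary. Let $N_j\in\Lie P^1$ be the logarithms of the local monodromies. The map
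\[
\Psi=\exp\Bigl(-\sum z_jN_j\Bigr)\tilde f
\]
is single valued. It describes the Hodge filtration in the standard frame of the canonical extension. By admissibility, it extends to a holomorphic map from the polydisc to $\mathcal F$, hence to $\check\cX$. On the polydisc we put $\overline E=\Psi^*\check E$. Away from the boundary, the action of $\exp(\sum z_jN_j)$ identifies it with $f^*E$. This construction is exact in $E$.

Every algebraic representation of $Q$ is a subquotient of a sum of tensor constructions on the fixed representation. Hence $\check E=\check E_1/\check E_2$, where $\check E_2\subseteq\check E_1$ are homogeneous subbundles of the trivial bundle attached to such a sum. The bundles $\Psi^*\check E_i$ are subbundles of the canonical extension $\overline\cV$ of the corresponding variation.

The mixed Hodge metric on $\cV$ is invariant under $P^1(\R)^+$. It is also invariant under $U(\C)$, since $\Lie U$ has type $(-1,-1)$. It therefore induces an invariant metric on $E$. By Lemma~\ref{lem:growth} this metric has logarithmic growth on $\overline E$, because logarithmic growth passes to subbundles and quotients. The same then holds for all invariant metrics.

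Since the growth condition determines the extension, the local extensions glue. The result is algebraic by GAGA.
\end{proof}

\begin{prop}\label{prop:tempered}
The curvature of $f^*E$ is tempered for every invariant metric on $E$.
\end{prop}

\begin{proof}
The complex group $U(\C)$ acts freely and properly on $\cX$. It acts holomorphically and by isometries on $\check E|_\cX$. Hence this holomorphic hermitian bundle descends to $\cX/U(\C)$, where it is homogeneous under $P^1(\R)^+$.

Give $K_S$ an invariant metric and put $T=c_1(K_S)+\beta_0$. The first summand is the pull-back of a K\"ahler form on $\cD$. The second is semipositive, and positive along the fibres. So $T$ is an invariant K\"ahler form on $\cX/U(\C)$. By transitivity, the norm of the curvature with respect to $T$ is constant.

The line bundle $K_S$ is automorphic, so its metric has logarithmic growth by Proposition~\ref{prop:ext}. The metric of $L_0$ is adelic. By Lemma~\ref{lem:mass}, $f^*T$ has finite mass. The curvature of $f^*E$ is bounded with respect to $f^*T+\omega$.
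\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first two parts follow from Propositions~\ref{prop:ext} and~\ref{prop:twist}. Together with Proposition~\ref{prop:tempered}, they give the hypotheses of Theorem~\ref{thm:cw}, which proves the third part.
\end{proof}

\begin{rem}
The proof of Proposition~\ref{prop:tempered} shows that every invariant form on $\cA$ pulls back to a tempered form on $B$. This applies to the Bott--Chern forms of exact sequences of automorphic bundles with invariant metrics, and to their derivatives. By Lemma~\ref{lem:stokes}, their $dd^c$-equations hold as equations of currents on $X$, without boundary terms.
\end{rem}

\section{Proportionality}\label{sec:prop}

In this section we take $B=\cM$ and use the notation of Theorem~\ref{thm:B}. The measure $d\chi$ is normalized so that $M$ has covolume $1$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first equality is part of Theorem~\ref{thm:A}. Since $E\mapsto\overline E$ is exact, the number $\Phi(\overline E)\cdot\bL_\phi^{\,n-q}$ does not change when each representation of $Q$ is replaced by its semisimplification. Neither does $\int_{\check\cD}\Phi(\check E)$. A semisimple representation is trivial on the unipotent radical of $Q$, which contains $Q\cap W(\C)$. We may therefore assume that all bundles are pulled back from fully decomposed bundles on $S$. As the integral does not depend on the invariant metrics, we may take these to be pulled back too.

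Now $\Phi(E,h)$ comes from an invariant $(q,q)$-form on $S$. It vanishes if $q>d$. If $q=d$, its integral over $S$ is $v(S)\int_{\check\cD}\Phi(\check E)$, by proportionality in the pure case \cite[Theorem~3.2]{Mum}.

Consider the powers of \eqref{eq:curv}. We have $\sigma_\phi^{r+1}=0$. By Lemma~\ref{lem:jacobi}, a product of more than $a$ of the forms $\beta_L$ and $\beta_\chi$ vanishes. So $c_1(L_\phi)^{n-q}=0$ if $q<d$, and
\[
c_1(L_\phi)^{a+r}=\binom{a+r}{r}\,\sigma_\phi^r\wedge\bigl(\beta_L+\beta_{\nabla\phi(u)}\bigr)^a .
\]
We integrate this form over a fibre of $\cM\to S$. The last factor has top degree along $A$, so only the restriction of $\sigma_\phi^r$ to the orbits of $\T$ matters. On such an orbit, $\trop$ pushes $\sigma_\phi^r$ forward to the measure $r!\det(-\phi_{kl})\,du$. The fibre integral is therefore
\[
\frac{(a+r)!}{a!}\int_{N_\R}p_L\bigl(\nabla\phi(u)\bigr)\det(-\phi_{kl})\,du=\frac{(a+r)!}{a!}\int_{\Delta_\phi}p_L(\chi)\,d\chi .
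\]
Here we used that almost every point of $\Delta_\phi$ has exactly one preimage under $\nabla\phi$. The result does not depend on the fibre, and Fubini's theorem concludes the proof.
\end{proof}

Products of several different bundles $L_\phi$ are obtained by polarization, because addition of concave functions corresponds to Minkowski addition of the sets $\Delta_\phi$.

\subsection*{Applications}

\begin{cor}\label{cor:hs}
Let $E$ be an automorphic vector bundle on $\cM$ and let $k\ge0$ be an integer. Assume that $\beta_L+\beta_\chi\ge0$ for all $\chi\in\Delta_\phi$. Then
\[
\lim_{\ell\to\infty}\frac{\dim H^0_{\mathrm{mod}}\bigl(\cM,E\otimes(K_S^k\otimes L_\phi)^\ell\bigr)}{\ell^n}
=\frac{\rk(E)\,k^d}{d!\,a!}\int_Sc_1(K_S)^d\int_{\Delta_\phi}p_L(\chi)\,d\chi .
\]
\end{cor}

\begin{proof}
The metric of $K_S^k\otimes L_\phi$ is adelic, and it is semipositive by \eqref{eq:curv}. Apply Proposition~\ref{prop:hs} and expand $(k\,c_1(K_S)+c_1(L_\phi))^n$. By Theorem~\ref{thm:B}, only the term containing $c_1(K_S)^d$ contributes.
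\end{proof}

\begin{exa}
Let $S$ be a modular curve and let $\overline\lambda$ be the canonical extension of its Hodge bundle $\lambda$. On the universal elliptic curve $\mathcal E$, the bundle of Jacobi forms of weight $4$ and index $4$ is $\lambda^4\otimes L$, where $L$ is of Jacobi type and has degree $8$ on the fibres. By Theorem~\ref{thm:B}, its $b$-divisor has degree $2\cdot4\cdot8\deg\overline\lambda=64\deg\overline\lambda$, as in \cite{BKK}.

Now let $\cM$ be the Poincar\'e torsor over $\mathcal E\times_S\mathcal E$, so that $d=1$, $a=2$ and $r=1$. Let $L$ be the exterior product of symmetric rigidified bundles of degrees $e_1,e_2>0$. Then $p_L(\chi)=2(e_1e_2-\chi^2)$. The largest set allowed in Corollary~\ref{cor:hs} is $\Delta_\phi=[-\sqrt{e_1e_2},\sqrt{e_1e_2}]$, and for this choice
\[
\overline\lambda\cdot\bL_\phi^{\,3}=3\deg\overline\lambda\int_{\Delta_\phi}2(e_1e_2-\chi^2)\,d\chi=8(e_1e_2)^{3/2}\deg\overline\lambda .
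\]
\end{exa}

\section{Variations of mixed Hodge structure}\label{sec:vmhs}

In this section we prove Theorem~\ref{thm:C}. Lemma~\ref{lem:growth} holds for every admissible variation, so only the curvature is at issue. General formulae for this curvature were given by G.~Pearlstein and C.~Peters in \cite{PP}.

\subsection*{Adjacent weights and biextensions}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:C}]
Let $P^1$ now be the group of automorphisms of a fibre of $\VV$ which preserve the weight filtration and the graded polarizations. Put $U=\exp(W_{-2}\End)$ and $V=\Gr^W_{-1}\End$. The group $P^1(\R)U(\C)$ acts transitively on the period domain $\cX$ \cite{Pea}. By hypothesis $\Lie U$ has type $(-1,-1)$, so this group preserves the mixed Hodge metric. As in Proposition~\ref{prop:tempered}, the hermitian Hodge bundles descend to homogeneous bundles on $\cX/U(\C)\simeq\cD\times V(\R)$, where $\cD$ is the period domain of $\Gr^W$.

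Let $\beta$ be the constant $2$-form on $V(\R)$ given by the polarization, and consider the invariant form
\[
T=\sum_pc_1(F^p\Gr^W)+\beta .
\]
By Griffiths' curvature formula, the sum over $p$ is positive definite on the horizontal tangent bundle of $\cD$. The $V$-component of a horizontal vector lies in $V^{-1,0}\oplus V^{0,-1}$. There $\beta$ is positive by the Hodge--Riemann relations, for the appropriate choice of sign (see \cite{Hai}). Hence $T$ is positive definite on the horizontal subbundle of $\cX/U(\C)$. By homogeneity, the restriction of the curvature to this subbundle is bounded with respect to $T$.

The period map is horizontal, so it remains to show that the pull-back of $T$ to $B$ has finite mass. For the first summand this follows from logarithmic growth and Lemma~\ref{lem:mass}. The extensions $W_k/W_{k-2}$ define an admissible normal function with values in the intermediate Jacobian of $V$. The pull-back of $\beta$ is a positive multiple of the curvature of its biextension metric \cite{Hai}. P.~Brosnan and G.~Pearlstein \cite{BP} proved that local potentials of this curvature extend to plurisubharmonic functions on $X$, after adding multiples of the logarithms of the absolute values of the boundary coordinates. So the second summand also has finite mass.

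The curvature of the Hodge bundles is thus tempered, and we conclude by Lemma~\ref{lem:growth} and Theorem~\ref{thm:cw}.
\end{proof}

\subsection*{A non-integrable Chern form}

Let $k\ge1$. Let $J\subseteq\Z[t_1,t_2]$ be spanned by the monomials $t_1^it_2^j$ with $i\le1$ and $j\le k-1$, and put
\[
V_k=J\oplus\Z\,t_2^k .
\]
Give $J$ the weight $-k$ and $V_k/J$ the weight $0$. For a pair $\tau=(\tau_1,\tau_2)$ of points in the upper half plane, let $F^{j-k}_\tau$ consist of the elements of $V_k\otimes\C$ which vanish to order at least $j$ at $\tau$. Then $J=J_1\otimes\operatorname{Sym}^{k-1}J_2$, where $J_i=\langle1,t_i\rangle$ is the polarized Hodge structure of weight $-1$ of the elliptic curve with period $\tau_i$. The quotient $V_k/J$ is $\Z(0)$.

Put $\tau_1=z_1+z_2$ and $\tau_2=z_2$, with $z_1,z_2$ in the upper half plane. Let $\partial_i=\partial/\partial t_i$. Then
\[
F_\tau=\exp(z_1N_1+z_2N_2)F_0,\qquad N_1=-\partial_1,\quad N_2=-\partial_1-\partial_2,
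\]
where $F_0$ is the filtration by the order of vanishing at $0$. Since $N_iF^p\subseteq F^{p-1}$, this defines a variation $\VV_k$ on the product of two punctured discs with coordinates $e^{2\pi iz_1}$ and $e^{2\pi iz_2}$.

The variation is an admissible nilpotent orbit. Indeed, $F_0$ induces the limit filtrations on the graded pieces. The relative monodromy filtration of $N_1$ exists because $N_1$ preserves the splitting $J\oplus\Z t_2^k$. For $N_2$ and for $N_1+N_2$, it is the filtration which gives a monomial of degree $j$ the weight $2(j-k)$.

\begin{prop}\label{prop:example}
Write $\tau_j=x_j+iy_j$. For the mixed Hodge metric of $\VV_k$ there is a constant $c>0$ such that
\[
c_2(F^0)=\frac{c\,(k-1)(k-2)}{16\pi^2}\,\frac{y_2^{k-1}}{y_1^3}\,dx_1\wedge dy_1\wedge dx_2\wedge dy_2 .
\]
\end{prop}

\begin{proof}
The bundle $F^0$ has the local holomorphic frame
\[
s=(t_1-\tau_1)(t_2-\tau_2)^{k-1},\qquad\nu=(t_2-\tau_2)^k .
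\]
The section $s$ spans $I^{0,-k}$, and its squared norm is $w=c\,y_1y_2^{k-1}$ for some $c>0$. By \eqref{eq:deligne}, the elements of $I^{0,0}$ vanish at $\bar\tau$. So $I^{0,0}$ is spanned by the unit vector $\nu-\mu s$, where $\mu=y_2/y_1$.

In the orthogonal splitting $F^0=I^{0,-k}\oplus I^{0,0}$, the operator $\bar\partial$ has the off-diagonal entry $b=-\bar\partial\mu\otimes s$. Put $\sigma=w\,\partial\mu\wedge\bar\partial\mu$, so that $b\wedge b^*=-\sigma$. Let $\nabla'+\nabla''$ denote the Chern connections of $I^{0,-k}$ and of its dual, and let $\Theta_0$ be the curvature of $I^{0,-k}$. The curvature of $F^0$ is
\begin{equation}\label{eq:matrix}
\Theta=\begin{pmatrix}\Theta_0+\sigma&\nabla'b\\-\nabla''b^*&-\sigma\end{pmatrix}.
\end{equation}
We have $\nabla''b=0$ and $\nabla'b^*=0$, and hence $\nabla'\nabla''b^*=-\Theta_0\wedge b^*$. Since $\sigma^2=0$, it follows that
\[
\partial\bar\partial\sigma=-\partial\bar\partial(b\wedge b^*)=\nabla'b\wedge\nabla''b^*-\Theta_0\wedge\sigma=\det\Theta .
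\]
Thus $c_2(F^0)=dd^c\eta$, where
\[
\eta=w\,d\mu\wedge d^c\mu=\frac i{8\pi}\sum_{j,l}\eta_{jl}\,d\tau_j\wedge d\bar\tau_l
\]
has the coefficients
\[
\eta_{11}=c\,\frac{y_2^{k+1}}{y_1^3},\qquad\eta_{12}=\eta_{21}=-c\,\frac{y_2^k}{y_1^2},\qquad\eta_{22}=c\,\frac{y_2^{k-1}}{y_1}.
\]
The density of $dd^c\eta$ is $1/(16\pi^2)$ times
\[
\frac{\partial^2\eta_{11}}{\partial y_2^2}+\frac{\partial^2\eta_{22}}{\partial y_1^2}-2\,\frac{\partial^2\eta_{12}}{\partial y_1\partial y_2}=c\,\bigl(k(k+1)+2-4k\bigr)\frac{y_2^{k-1}}{y_1^3},
\]
as claimed.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:C}]
Every neighbourhood of the origin contains the region given by $y_1/3<y_2<2y_1/3$ and $y_1>R$, for some $R$. If $k\ge3$, Proposition~\ref{prop:example} shows that the integral of $c_2(F^0)$ over this region is a positive multiple of $\int_R^\infty y_1^{k-3}\,dy_1=\infty$.
\end{proof}

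\begin{rem}
The two remaining values of $k$ are also instructive.
\begin{enumerate}
\item The variation $\VV_1$ is the standard one on the universal elliptic curve near a node of the boundary. The entry $\sigma$ of \eqref{eq:matrix} is then a multiple of the Chern form of the Jacobi bundle, which does not have Poincar\'e growth. So invariant metrics on automorphic bundles need not be good in Mumford's sense, although by Theorem~\ref{thm:A} their Chern classes need no correction.
\item For $k=2$ the form $c_2(F^0)$ vanishes. However, the Bott--Chern form $\eta$, which compares $F^0$ with its graded bundle, has a residue at the origin. With $\rho$ as in Lemma~\ref{lem:stokes}, we have
\[
\int\eta\wedge dd^c\rho(y_1/R)=\frac c{16\pi^2}\int_0^\infty\frac{\rho''(y_1/R)}{R^2}\int_0^{y_1}\frac{y_2}{y_1}\,dy_2\,dy_1=\frac c{32\pi^2}
\]
for every $R$. Thus boundary terms appear in Stokes' theorem already for weights $0$ and $-2$, once the hypothesis in the first part of Theorem~\ref{thm:C} is dropped.
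\end{enumerate}
\end{rem}

\end{document}
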